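\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\vp}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\tr}{{\rm tr}}
\def\hat{\widehat}

\begin{document}
\title{Sidon sets, classical groups and Jordan's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the Sidon sets in the dual of an arbitrary compact group. Apart from a set of bounded degree, they are finite unions of independent families of standard representations of $SU(n)$, $SO(n)$ and $Sp(n)$, up to a bounded factor in the degree. The case of bounded degree reduces to quasi-independent characters of Abelian subgroups. We also extend Pisier's entropy criterion and the Bourgain--Milman cotype dichotomy to all compact groups, and we decide which compact groups have an infinite Sidon set. The description rests on a gap phenomenon: irreducible characters whose $L_p$-norms are $o(p/\log p)$ are automatically subgaussian, and this happens exactly when the range has dimension of the order of the square of the degree, or the degree is bounded.
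\end{abstract}

\noindent Throughout, $G$ is a compact group, $G^0$ its identity component, $m_G$ its Haar probability and $\hat G$ its unitary dual. We write $d_\pi$ and $\chi_\pi$ for the degree and the character of $\pi\in\hat G$. Subsets of $\hat G$ are always assumed not to contain the trivial representation. The notation $x\lesssim y$ means $x\le Ky$ with $K$ a numerical constant, and $x\approx y$ means $x\lesssim y\lesssim x$.

Given $\Lambda\subset\hat G$, a $\Lambda$-polynomial is a finite sum $f=\sum_{\pi\in\Lambda}d_\pi\tr(a_\pi\pi)$. We set
$$\|f\|_\A=\sum d_\pi\tr|a_\pi|,\qquad \|f\|_{\psi_2}=\inf\Big\{c>0\ \Big|\ \int e^{|f/c|^2}dm_G\le e\Big\}.$$
Let $S(\Lambda)$ and $sg(\Lambda)$ be the best constants in the inequalities
$$\|f\|_\A\le S(\Lambda)\|f\|_\infty,\qquad \|f\|_{\psi_2}\le sg(\Lambda)\|f\|_2 .$$
The set $\Lambda$ is called \emph{Sidon} if $S(\Lambda)<\infty$. By theorems of Fig\`a-Talamanca and Rider \cite{FTR} and of Pisier (see \cite{MP,P5}), this is equivalent to $sg(\Lambda)<\infty$. We denote by $C_\Lambda$ the closure of the $\Lambda$-polynomials in $C(G)$.

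For Abelian $G$, Sidon sets were characterized by Pisier \cite{P1,P2} in terms of metric entropy and in terms of quasi-independent subsets, and by Bourgain and Milman \cite{BM} in terms of the cotype of $C_\Lambda$. For non-Abelian $G$, even the existence of infinite Sidon sets has been understood only for special classes. The degrees in a Sidon set are bounded if $G$ is a Lie group (Cecchini \cite{Ce}) or is profinite (Hutchinson \cite{Hu2}). Connected groups were treated by Cartwright and McMullen \cite{CM} and Wilson \cite{Wi}, who brought out the role of the classical groups.

Our starting point is the paper \cite{BP} of Breuillard and Pisier. They deduce from Jordan's theorem that representations of large degree with finite or amenable range have large Sidon constant. They close by announcing a structural description of the irreducible subgroups of $U(d)$ with bounded constant. No statement is given there, and we know of no published version. We give such a description, and more generally a description of all Sidon sets of all compact groups. It involves two kinds of building blocks.

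By a \emph{classical group of degree $n$} we mean one of the subgroups $SU(n)$, $SO(n)$, $Sp(n/2)$ of $U(n)$, with $n\ge9$. The \emph{simple factors} of $G$ are the connected simple Lie groups that are normal in $G^0$. They commute with each other and are permuted by $G$. Each simple factor of $\pi(G)$ is the image of a unique simple factor of $G$ (see \cite{HM}). A family $(\lambda_j)$ of one-dimensional characters is \emph{quasi-independent} if $\prod\lambda_j^{\vp_j}=1$ with $\vp_j\in\{-1,0,1\}$ forces all the $\vp_j$ to vanish.

\begin{dfn}
A set $\Lambda\subset\hat G$ is \emph{$C$-standard} if there are simple factors $(S_\pi)_{\pi\in\Lambda}$ of $G$ with the following two properties. First, $\pi(S_\pi)$ acts as a classical group on some subspace of dimension at least $d_\pi/C$. Second, $\pi$ is trivial on $S_{\pi'}$ whenever $\pi'\ne\pi$. We say \emph{standard} if this holds for some $C$.

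The set $\Lambda$ is \emph{$C$-elementary} if $d_\pi\le C$ on $\Lambda$ and, for some closed subgroup $H\subset G$, there are one-dimensional subrepresentations $\lambda_\pi\subset\pi_{|H}$ such that $(\lambda_\pi)_{\pi\in\Lambda}$ is quasi-independent.
\end{dfn}

For a finite set $A\subset\hat G$ we put
$$W(A)=\sum\nolimits_{\pi\in A}d_\pi^2,\qquad \delta_A(s,t)=\max\nolimits_{\pi\in A}\|\pi(s)-\pi(t)\|.$$
Let $M(A,\beta)$ be the least number of sets of $\delta_A$-diameter at most $\beta$ that cover $G$.

\begin{thm}[Characterization of Sidon sets]\label{main}
For any compact group $G$ and any $\Lambda\subset\hat G$, the following are equivalent.
\begin{itemize}
\item[(i)] $\Lambda$ is a Sidon set.
\item[(ii)] $\Lambda$ is the union of a Sidon set of bounded degree and of finitely many standard sets.
\item[(iii)] There is $C$ such that every finite $A\subset\Lambda$ contains a set $B$ with $W(B)\ge W(A)/C$ that is either $C$-standard or $C$-elementary.
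\item[(iv)] There is $c>0$ such that $\log M(A,1/2)\ge cW(A)$ for every finite $A\subset\Lambda$.
\item[(v)] The Banach space $C_\Lambda$ has finite cotype.
\end{itemize}
\end{thm}

By the Maurey--Pisier theorem, (v) says that $C_\Lambda$ does not contain $\ell_\infty^n$'s uniformly. The implication (iv) $\Rightarrow$ (i) shows that a sequence $(\pi_n)$ with $\sup S(\{\pi_n\})<\infty$ and $d_{\pi_n}^2\ge\sum_{j<n}d_{\pi_j}^2$ is Sidon. This was considered unlikely in \cite[\S4]{P6}.

The first step towards (ii) is an estimate of the mean width
$$w(G)=\E\sup\nolimits_{t\in G}|\tr(g_dt)|$$
of a subgroup $G\subset U(d)$. Here $g_d$ has independent complex Gaussian entries of variance $1/d$. In \cite{BP} it is shown that $w(G)\lesssim\sqrt{d\log 2d}$ when $G$ is amenable as a discrete group, and that this is attained by the signed permutation matrices. In general, the only other contribution is the dimension of $G$ as a Lie group.

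\begin{thm}\label{dim}
If $G\subset U(d)$ is closed and irreducible, with character $\chi$, then
$$\sqrt{\dim G}\ \lesssim\ w(G)\ \approx\ d/\|\chi\|_{\psi_2}\ \lesssim\ \sqrt{\dim G+d\log 2d}.$$
\end{thm}

A subgaussian bound means that $L_p$-norms grow like $\sqrt p$. In large degree, much less is needed to force the structure in (ii), and sums of characters suffice.

\begin{thm}[A gap in the growth of moments]\label{gap}
Let $\varphi(p)=o(p/\log p)$. There is a constant $C$, depending only on $\varphi$, with the following property. If $\Lambda\subset\hat G$ satisfies
\begin{equation}\label{mom}
\Big\|\sum\nolimits_{\pi\in A}\chi_\pi\Big\|_p\le\varphi(p)|A|^{1/2}\qquad\text{for all finite }A\subset\Lambda\text{ and all }p\ge2,
\end{equation}
then $\{\pi\in\Lambda\mid d_\pi>C\}$ is a union of at most $C$ sets that are $C$-standard.
\end{thm}

The rate $p/\log p$ is optimal (Remark \ref{sharp}). Specializing to singletons answers the question left in \cite{BP}.

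\begin{cor}\label{local}
For irreducible representations $\pi_k:G_k\to U(d_k)$ with characters $\chi_k$, the following are equivalent.
\begin{itemize}
\item[(i)] $\sup_kS(\{\pi_k\})<\infty$, or equivalently $\sup_k\|\chi_k\|_{\psi_2}<\infty$.
\item[(ii)] $\sup_k\|\chi_k\|_p=o(p/\log p)$ as $p\to\infty$.
\item[(iii)] There is $C$ such that $\{\pi_k\}$ is $C$-standard whenever $d_k>C$.
\item[(iv)] There is $C$ such that $d_k^2\le C(1+\dim\pi_k(G_k))$ for all $k$.
\end{itemize}
\end{cor}

\begin{cor}\label{exist}
The dual of a compact group $G$ contains an infinite Sidon set if and only if, for some $c>0$, infinitely many $\pi\in\hat G$ satisfy $1+\dim\pi(G)\ge c\,d_\pi^2$.
\end{cor}

\begin{cor}\label{deg}
A set $\Lambda\subset\hat G$ is Sidon if and only if the sets $\Lambda_d=\{\pi\in\Lambda\mid d_\pi=d\}$ are Sidon with a constant independent of $d$.
\end{cor}

Theorem \ref{dim} is proved in \S\ref{s1} and Theorem \ref{gap} in \S\ref{s2}. Entropy, cotype and bounded degree are treated in \S\S\ref{s3}--\ref{s5}, and the proofs are completed in \S\ref{s6}.

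\section{Jordan's theorem and the dimension}\label{s1}

We use the following facts.

(a) A compact Lie group $G$ has a finite subgroup $F$ with $G=G^0F$ \cite{BS}.

(b) A finite subgroup of $U(d)$ has a normal Abelian subgroup of index at most $\exp O(d\log2d)$. This is Jordan's theorem with Collins' bound \cite{Co}.

(c) Let $S$ be a compact connected simple Lie group with a nontrivial irreducible representation of degree $n$. Then $\dim S\lesssim n$, unless the image is a classical group of degree $n$. In the latter case $n^2/3\le\dim S\le n^2$, no nontrivial representation of $S$ has degree less than $n$, and the one of degree $n$ is unique up to duality. These are well known consequences of Weyl's dimension formula.

(d) If $L\subset U(d)$ is connected and semisimple, every element of $L$ is $e^X$ with $X\in{\rm Lie}(L)$ and $\|X\|\le2\pi d$. Indeed, take $X$ conjugate to a point of the fundamental alcove, so that all roots have modulus at most $2\pi$ on it. In each irreducible component the weights sum to zero, and any two are joined by fewer than $d$ root steps.

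\begin{lem}\label{str}
Let $G\subset U(d)$ be closed and irreducible. Then either $\dim G\lesssim d$, or the following holds.

$(*)$ There are simple factors $S_1,\dots,S_r$, forming one conjugacy class of $G$, and a decomposition $\C^d=V_1\oplus\dots\oplus V_r$. The group $S_i$ acts trivially on $V_j$ for $j\ne i$. The space $V_i$ is a sum of $m$ subspaces, on each of which $S_i$ acts as a classical group of degree $n$. Thus $d=rmn$. Moreover $N=S_1\cdots S_r$ satisfies $\dim G-\dim N\lesssim d$.
\end{lem}

\begin{proof}
By Clifford's theorem, $\C^d$ is a sum of $d/s$ irreducible $G^0$-modules of the same degree $s$, all conjugate under $G$. Each is a tensor product of irreducible modules of degrees $n_i\ge2$ for some of the simple factors, and $\prod n_i=s$. The center of $G^0$ acts on it by scalars.

Since $x^2/\log x$ increases for $x\ge2$, the indices with $n_i\le\sqrt s$ satisfy $\sum n_i^2\le2s$. At most one index has $n_i>\sqrt s$. If there is none, or if the corresponding image is not classical, then by (c) the image of $G^0$ on each module has dimension $\lesssim s$. Hence $\dim G\lesssim d$.

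Otherwise each module has exactly one classical tensor factor of degree $n>\sqrt s$. The simple factors so obtained form a conjugacy class $S_1,\dots,S_r$. By (c), no module is nontrivial for two of them. Grouping the modules accordingly gives the $V_i$, which $G$ permutes transitively. The center and the remaining simple factors have an image of dimension $\lesssim s$ on each module, so their total dimension is $\lesssim d$.
\end{proof}

\begin{lem}\label{ball}
Let $G\subset U(d)$ be closed and irreducible. Then
$$-\log m_G(\{\Re\chi\ge d/2\})\lesssim\dim G+d\log2d.$$
\end{lem}

\begin{proof}
By (a) and Lemma \ref{str}, $G=NLZF$. Here $N$ is trivial or as in $(*)$, $L$ is connected and semisimple with $\dim L\lesssim d$, $Z$ is a torus and $F$ is finite. Cover each of the four groups by sets of diameter at most $1/8$ in operator norm. The logarithm of the number of sets needed is
\begin{itemize}
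\item $\lesssim rn^2\lesssim\dim G$ for $N$, by comparison of volumes in $(M_n)^r$;
\item $\lesssim d\log2d$ for $L$, by (d), since the exponential is $1$-Lipschitz on ${\rm Lie}(L)$;
\item $\lesssim d$ for $Z$, as for any Abelian subgroup, by diagonalization;
\item $\lesssim d\log 2d$ for $F$, by (b) and the preceding case.
\end{itemize}
The products of these sets cover $G$ and have diameter at most $1/2$. Each has a translate contained in $\{\|t-1\|\le1/2\}$, and on this ball $\Re\chi\ge d/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
The equivalence $w(G)\approx d/\|\chi\|_{\psi_2}$ is proved in \cite[\S\S4--5]{BP}. The upper bound then follows from Lemma \ref{ball} and Markov's inequality.

For the lower bound, let $D=\dim G\ge1$. Let $\|\cdot\|_2$ and $\|\cdot\|_4$ be the Schatten norms for the normalized trace. Let $X$ be a Gaussian vector in ${\rm Lie}(G)$, isotropic for $\|\cdot\|_2$, with $\E\|X\|_2^2=1$. The matrix $\E X^2$ commutes with $G$, so it equals $-1$. Wick's formula gives $\E\|X\|_4^4\le3$, since the crossing term is bounded by a non-crossing one by Cauchy--Schwarz. Hence $\|X\|_4^2\le3$ with probability at least $1/2$.

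On the other hand, a $\|\cdot\|_2$-ball of radius $1/10$ has probability at most $(e/100)^{D/2}\le6^{-D}$. So there are at least $3^D$ points $X_j\in{\rm Lie}(G)$ that are $1/10$-separated and satisfy $\|X_j\|_4^2\le3$. With $\eta=1/100$ and $i\ne j$ we get
$$\|e^{\eta X_i}-e^{\eta X_j}\|_2\ge\eta\|X_i-X_j\|_2-\tfrac12\eta^2(\|X_i\|_4^2+\|X_j\|_4^2)\ge7\cdot10^{-4}.$$
Sudakov's minoration yields $w(G)\gtrsim\sqrt D$.
\end{proof}

\begin{rem}[Roughly dense subgroups]
Let $\alpha<\sqrt2$ and let $G\subset U(d)$ be closed, possibly reducible. Suppose that every unitary is within $\alpha$ of a unimodular multiple of an element of $G$, for the norm $\|\cdot\|_2$. Then, for large $d$, some simple factor of $G$ acts as a classical group on a subspace of dimension at least $c_\alpha d$.

Indeed, $w(G)\gtrsim(2-\alpha^2)d$, as in \cite{BP}. Let $G_i\subset U(d_i)$ be the images of $G$ in the irreducible components. By Theorem \ref{dim} and Cauchy--Schwarz,
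$$w(G)\le\sum(d_i/d)^{1/2}w(G_i)\lesssim\Big(\sum\dim G_i+d\log2d\Big)^{1/2}.$$
So $\dim G_i\gtrsim(2-\alpha^2)^2dd_i$ for some $i$. Then $G_i$ satisfies $(*)$, and $\dim G_i\lesssim d_in$.
\end{rem}

\section{Subgaussian characters}\label{s2}

For a closed subgroup of $U(n)$, the moment $\int|\tr|^{2k}$ is the dimension of the commutant of the $k$-th tensor power. It can therefore only increase on passing to a subgroup. For $U(n)$ itself, it counts the permutations of $k$ letters with no increasing subsequence of length $n+1$ \cite{Ra}. The proportion of permutations having such a subsequence is at most $\binom k{n+1}/(n+1)!$, which is at most $1/2$ when $k\le n^2/16$. Consequently, on any closed subgroup of $U(n)$,
\begin{equation}\label{low}
\|\tr\|_{2k}\gtrsim\min(\sqrt k,n)\qquad(k\ge1).
\end{equation}

\begin{lem}\label{one}
Let $\varphi(p)=o(p/\log p)$. There is $C_0=C_0(\varphi)$ with the following property. If $G\subset U(d)$ is closed and irreducible, $d>C_0$, and $\|\chi\|_p\le\varphi(p)$ for all $p\ge2$, then $(*)$ holds with $rm\le C_0$.
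\end{lem}

\begin{proof}
Let $p_0=\dim G+d\log2d$. Lemma \ref{ball} gives $d\lesssim\|\chi\|_{p_0}\le\varphi(p_0)$. Hence $p_0/(d\log d)\to\infty$ as $d\to\infty$, at a rate depending only on $\varphi$. So $(*)$ holds for large $d$. Since $\dim N\le dn/m$, we also have $n/(m\log d)\to\infty$.

The group $G$ permutes the isotypic components of $N$ transitively. Suppose there are $r'$ of them, each of multiplicity $m'$. Then $r'm'=rm$ and $m'\le m$. As $G$ normalizes the algebra generated by $N$, it lies in the group $\mathcal G$ generated by $(U(n)\otimes U(m'))^{r'}$ and the permutations of the $r'$ blocks. Put
$$k=m'^2+\lceil\log r'\rceil,\qquad p=2kr'.$$
For large $d$ we have $k\le n^2$.

On $\mathcal G^0$ the trace is a sum of $r'$ independent copies $Y_i$ of $Y=\tr(u)\tr(v)$, where $u\in U(n)$ and $v\in U(m')$ are independent. By \eqref{low}, $\|Y\|_{2k}\gtrsim m'\sqrt k$. The law of $Y$ is rotation invariant, so all terms in the expansion of $\E|\sum Y_i|^p$ are non-negative. Keeping only one,
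$$\E\Big|\sum Y_i\Big|^p\ge\Big(\frac{(kr')!}{(k!)^{r'}}\Big)^2\|Y\|_{2k}^p\ge(r'/e)^p\|Y\|_{2k}^p.$$
The index of $\mathcal G^0$ in $\mathcal G$ is $r'!\le e^p$. Therefore
$$\varphi(p)\ge\|\chi\|_{L_p(G)}\ge\|\tr\|_{L_p(\mathcal G)}\gtrsim r'm'\sqrt k=\frac{pm'}{2\sqrt k}\gtrsim\frac p{\sqrt{\log p}}.$$
This bounds $p$ in terms of $\varphi$, and $rm=r'm'\le p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We consider only those $\pi\in\Lambda$ with $d_\pi>D$, where $D\ge C_0^2$ will be chosen below. Lemma \ref{one} applies to $\pi(G)$. Its factors $S_1,\dots,S_r$ come from a conjugacy class of $r$ simple factors of $G$. Let $S_\pi$ be one of these and let $N_\pi$ be their product. The degree $n_\pi$ of the classical group satisfies $n_\pi\ge d_\pi/C_0>C_0$.

Suppose $N_{\pi'}\ne N_\pi$. Then $\pi(S_{\pi'})$ lies in the commutant of $\pi(N_\pi)$, which is a sum of matrix algebras of size at most $C_0<n_{\pi'}$. So $\pi$ is trivial on $S_{\pi'}$. Thus any set on which $\pi\mapsto N_\pi$ is injective is $C_0$-standard. It remains to bound the fibers of this map.

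Let $A$ consist of $k$ representations with the same $N_\pi=N=S_1\cdots S_r$, and assume $k\le(D/C_0)^2$. Let $f=\sum_{\pi\in A}\chi_\pi$, and let $Z$ be the centralizer of $N$ in $G$. The subgroup $NZ$ is the kernel of $G\to{\rm Out}(N)$, so its index is at most $2^rr!$. Each $\pi(Z)$ lies in an algebra of dimension at most $rm^2\le C_0^2$. Hence the set
$$Z_0=\{z\in Z\mid\delta_A(z,1)\le1/2\}$$
satisfies $-\log m_Z(Z_0)\lesssim C_0^2k$.

Fix $z\in Z_0$ and average $f(s_1\cdots s_rz)$ over $s_2,\dots,s_r$. The result is
$$a\,\tr\,\sigma(s_1)+b\,\overline{\tr\,\sigma(s_1)},$$
where $\sigma$ is the classical representation of $S_1$, and $b=0$ if $\sigma$ is self-dual. The numbers $a$ and $b$ are the traces of $z$ on the multiplicity spaces of $\sigma$ and $\bar\sigma$ in $\bigoplus_A\pi$. These spaces have total dimension at least $k$, so $\max(|a|,|b|)\ge k/4$. If $\sigma$ is not self-dual, its image is $SU(n)$, and averaging against a character of the center isolates either term.

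We now take $p=2k$, apply \eqref{low} and integrate over $Z_0$. This gives
$$\varphi(2k)\sqrt k\ge\|f\|_{2k}\ge c\,k^{3/2},$$
with $c>0$ depending only on $C_0$. Choose $k$ so that $\varphi(2k)<ck$, and then $D\ge C_0\sqrt k$. Every fiber then has fewer than $k$ elements.
\end{proof}

\begin{rem}\label{sharp}
For the signed permutation matrices, $|\chi|$ is at most the number of fixed points of a random permutation. The probability that it is at least $j$ is at most $1/j!$. Hence $\|\chi\|_p\lesssim p/\log p$ uniformly in $d$. These groups are finite and irreducible, so $o$ cannot be replaced by $O$ in Theorem \ref{gap} or Corollary \ref{local}.
\end{rem}

\begin{rem}
Collins' bound uses the classification of finite simple groups, but Theorem \ref{main} does not depend on it. As in \cite{BP}, one can use Blichfeldt's bound $\exp o(d^2)$ instead. Then $\|\chi\|_{\psi_2}\le C$ still forces $\dim G\gtrsim d^2/C^2$ for large $d$. Since $\dim N\le d^2/(rm^2)$, the conclusion of Lemma \ref{one} follows in the subgaussian case.
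\end{rem}

\section{Metric entropy and random Fourier series}\label{s3}

Let $A\subset\hat G$ be finite. For non-negative weights $x=(x_\pi)_{\pi\in A}$ put
$$\rho_x(s,t)^2=\sum\nolimits_{\pi\in A}x_\pi^2d_\pi\tr|\pi(s)-\pi(t)|^2,\qquad \mathcal I(x)=\int_0^\infty\big(\log N(G,\rho_x,u)\big)^{1/2}du,$$
where $N(G,\rho_x,u)$ is the covering number by balls of radius $u$. We write $\rho_B$ when $x$ is the indicator of $B$. We need two known results.

(e) One has $sg(A)\lesssim S(A)$ \cite{FTR}.

(f) If $\sum x_\pi d_\pi^2\le C\,\mathcal I(x)$ for all $x$, then $sg(A)\lesssim C$. Indeed, by \cite{MP}, $\mathcal I(x)\lesssim\E\|\sum x_\pi d_\pi\tr(u_\pi\pi)\|_\infty$ for independent uniform unitaries $u_\pi$. The conclusion is then the duality theorem of \cite{MP}, in which scalar coefficients suffice (see \cite[\S5]{BP}).

We also need a polynomial bound in Pisier's converse to (e). The following argument is that of \cite{P5}, and we include it to display the constant.

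\begin{lem}\label{pis}
One has $S(A)\lesssim sg(A)^4$.
\end{lem}

\begin{proof}
Let $\mathcal H\subset L_2(G)$ be the space of $A$-polynomials, viewed as a real Hilbert space. Let $(Z_h)_{h\in\mathcal H}$ be its canonical real Gaussian process, defined on $(\mathcal H,\gamma)$. Talagrand's comparison theorem \cite{Ta} gives
$$\int\max_j|\Re h_j|\,dm_G\le\kappa\,\E\max_j|Z_{h_j}|$$
for all finite families, with $1\le\kappa\lesssim sg(A)$. By L\'evy's extension theorem \cite{Le}, there is $T:L_1(\gamma)\to L_1(G)$ with $\|T\|\le\kappa$ and $TZ_h=\Re h$.

Let $f\in\mathcal H$, and let $\phi=\sum d_\pi\tr(u_\pi\pi)$ with each $u_\pi$ unitary. The kernel $\phi(t^{-1}s)$ defines a unitary operator $U$ on $\mathcal H$. For $0<\eta<1$, let $K_\eta\ge0$ be the Mehler kernel of $\eta U$. It has integral $1$ and acts on the $j$-th chaos as $\eta^j$ times an isometry. Thus, for a real orthonormal basis $(h_k)$,
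$$\sum Z_{Uh_k}\otimes Z_{h_k}=\eta^{-1}(K_\eta-1)+R,\qquad\|R:L_2(\gamma)\to L_2(\gamma)\|\le\eta.$$
The operator $T\otimes T$ maps the left side to $\Re\phi(t^{-1}s)$.

We integrate this identity against $f(t^{-1}s)$. The latter has the form $\langle y(s),y'(t)\rangle$, for Hilbert space valued functions $y,y'$ bounded by $\|f\|_\A^{1/2}$. Since $T^*$ has norm at most $\kappa$ on bounded Hilbert space valued functions, we obtain
$$\Big|\int f\,\Re\phi\,dm_G\Big|\le\kappa^2\big(2\eta^{-1}\|f\|_\infty+\eta\|f\|_\A\big).$$
The same holds for $i\phi$. Choose the $u_\pi$ so that $\int f\bar\phi=\|f\|_\A$, and take $\eta=(4\kappa^2)^{-1}$. Then $\|f\|_\A\le32\kappa^4\|f\|_\infty$.
\end{proof}

\begin{pro}\label{ent}
Let $0<\beta\le1/2$, and let $\vp$ be the minimum of $\log M(B,\beta)/W(B)$ over the non-empty $B\subset A$. Then $S(A)^{-2}\lesssim\vp$ and $S(A)\le K_\beta\,\vp^{-6}$, where $K_\beta$ depends only on $\beta$.
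\end{pro}

\begin{proof}
Let $B\subset A$ be non-empty and $W=W(B)$. The function $f=\sum_Bd_\pi\chi_\pi$ has $\|f\|_2^2=W$, and $\Re f\ge W/2$ on the ball $\{\delta_B(t,1)\le1/2\}$. This ball also has measure at most $1/2$, because a nontrivial unitary group has an element at distance at least $\sqrt2$ from $1$. Combining this with Markov's inequality,
\begin{equation}\label{small}
\log M(B,\beta)\ge-\log m_G(\{\delta_B(t,1)\le1/2\})\gtrsim W/sg(B)^2.
\end{equation}
By (e), the first assertion follows.

For the second, we first pass from $\delta_B$ to $\rho_B$. (For a single representation this step is in \cite[\S5]{BP}.) Let $X\subset G$ be a maximal set whose mutual $\delta_B$-distances exceed $\beta/2$. Then $|X|\ge M(B,\beta)\ge e^{\vp W}$. We claim that for $\eta\le1/2$, a $\rho_B$-ball of radius $\eta\sqrt W$ contains at most $\exp(K_\beta'\eta W)$ points of $X$.

Let $t$ be the center and $s$ a point of the ball. Let $k_\pi$ be the number of singular values of $\pi(s)-\pi(t)$ that exceed $\beta/10$. Then
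$$\sum d_\pi k_\pi\le R:=100\,\eta^2W/\beta^2.$$
The number of such families $(k_\pi)$ is at most
$$\eta^{-R}\sum\nolimits_{(k_\pi)}\eta^{\sum d_\pi k_\pi}\le\eta^{-R}(1-\eta)^{-W}.$$
The matrix $\pi(s)-\pi(t)$ is within $\beta/10$ of a matrix of rank $k_\pi$ and norm at most $2$. Such matrices have a $\beta/10$-net of size $\exp O_\beta(d_\pi k_\pi)$, as one sees by writing them as products of two rectangular matrices. Distinct points of $X$ give distinct families of net points, since $4\beta/10<\beta/2$. This proves the claim.

By a volume comparison $\vp=O_\beta(1)$. So we may take $\eta=c_\beta\vp$ with $c_\beta$ small, and we get
\begin{equation}\label{l2}
\log N\big(G,\rho_B,\eta\sqrt{W(B)}\big)\ge\vp W(B)/2\qquad\text{for all non-empty }B\subset A.
\end{equation}

Now fix weights $x$, and number $A$ so that $x_1\ge x_2\ge\cdots$. Let $B_j$ consist of the first $j$ representations, and let $W_j=W(B_j)$. Since $\rho_x\ge x_j\rho_{B_j}$, \eqref{l2} shows that $\log N(G,\rho_x,u)\ge\vp W_j/2$ for $u<\eta x_j\sqrt{W_j}$.

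Group the indices according to the interval $[2^l,2^{l+1})$ containing $W_j$, and let $J$ consist of the first index of each group. Any sum of distinct terms $\sqrt{W_j}$ with $j\in J$ is at most a constant times its largest term. Hence
$$\mathcal I(x)\gtrsim\sqrt\vp\int_0^\infty\sum_{j\in J}\sqrt{W_j}\,1_{\{u<\eta x_j\sqrt{W_j}\}}\,du=\eta\sqrt\vp\sum_{j\in J}x_jW_j.$$
In the group that starts at $j$, the weights are at most $x_j$ and the squared degrees add up to at most $2W_j$. Thus $\mathcal I(x)\gtrsim c_\beta\vp^{3/2}\sum x_\pi d_\pi^2$. We conclude by (f) and Lemma \ref{pis}.
\end{proof}

\section{Cotype}\label{s4}

The plan here is the one Bourgain and Milman \cite{BM} used for Abelian groups. We bound the entropy from below, with a loss that is only logarithmic in the Sidon constant, and compare with the polynomial bound of Proposition \ref{ent}. The use of Maurey's empirical method goes back to \cite{P3}.

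\begin{pro}\label{cot}
Let $2\le q<\infty$. If $A\subset\hat G$ is finite and $C_A$ has cotype $q$ with constant $C$, then $S(A)$ is bounded in terms of $q$ and $C$.
\end{pro}

\begin{proof}
There is a numerical $0<\beta\le1/2$ such that every $B$-polynomial $f$ satisfies
\begin{equation}\label{bern}
|f(ts)-f(t)|\le\|f\|_\infty/2\qquad\text{whenever }\delta_B(s,1)\le\beta.
\end{equation}
This is Bernstein's inequality for the sequence $j\mapsto f(ts^j)$. Its spectrum lies in the arc $\{|z-1|\le\beta\}$, and on that arc $z-1$ agrees with an absolutely convergent Fourier series of norm $\lesssim\beta$.

Let $S=S(A)$. Let $B\subset A$ attain the minimum $\vp$ in Proposition \ref{ent}, and write $W=W(B)$ and $M=M(B,\beta)=e^{\vp W}\ge2$.

On the $B$-polynomials we have $\|f\|_\A\le\sqrt W\|f\|_2$. A standard Gaussian vector for $\|\cdot\|_2$ has expected $\A$-norm $\sum d_\pi\E\,\tr|g_{d_\pi}|\gtrsim W$. Milman's form of Dvoretzky's theorem (see \cite{P4}) gives a subspace $Y$, of complex dimension $k\gtrsim W$, on which $\|\cdot\|_\A$ is $2$-equivalent to a Hilbert norm.

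Equip $Y$ with $\|\cdot\|_\infty$. Its distance to Hilbert space is at most $2S$, so its $K$-convexity constant is $\lesssim\log2S$ (see \cite{P4}). Therefore $Y^*$ has type $q/(q-1)$ with a constant $\tau\lesssim C\log2S$.

By \eqref{bern}, there are $M$ evaluation functionals $\xi_j$ that norm $Y$ up to a factor $2$. So the unit ball of $Y^*$ lies in the convex hull of the $4M$ points $\pm4\xi_j,\pm4i\xi_j$. By independent sampling and the type inequality, each point of this hull is within $8\tau\ell^{-1/q}$ of an average of $\ell$ of these points. With $\ell=\lceil(16\tau)^q\rceil$, the unit ball of $Y^*$ is thus covered by $(4M)^\ell$ balls of radius $1/2$. Comparing volumes gives $4^k\le(4M)^\ell$, whence $1\lesssim\ell\vp$.

Proposition \ref{ent} now gives $S\le(KC\log2S)^{6q}$ with $K$ numerical. This bounds $S$.
\end{proof}

\section{Bounded degree and Abelian subgroups}\label{s5}

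Jordan's theorem gives an Abelian subgroup of bounded index in each coordinate of a finite subgroup of $U(D)^n$. Their common preimage may nevertheless be trivial. In that case we find the required characters in a Sylow subgroup.

\begin{pro}\label{bdd}
Let $A\subset\hat G$ consist of $n$ representations of degree at most $D$, with $\log M(A,1/2)\ge\delta n$. Then $A$ contains a $D$-elementary set with at least $cn$ elements, where $c>0$ depends only on $D$ and $\delta$.
\end{pro}

\begin{proof}
In this proof $c$ denotes positive constants depending only on $D$ and $\delta$. We may replace $G$ by its image in $\prod_{\pi\in A}U(d_\pi)$. For a closed Abelian subgroup $T\subset G$, call \emph{weights} the characters of $T$ that occur in some $\pi\in A$. They separate the points of $T$. Each $\pi$ contains at most $D$ weights, so it suffices to find a subgroup $T$ with $cn$ quasi-independent weights.

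Write $G=ZLF$, where $Z$ is a torus, $L$ is connected and semisimple, and $F$ is finite. By Jordan's theorem each $\pi(F)$ has a normal Abelian subgroup of index at most $J=J(D)$. Let $F_0\subset F$ be the intersection of their preimages. It is normal in $F$ and Abelian.

For $H\subset G$, let $M(H)$ be the least number of sets of $\delta_A$-diameter at most $1/6$ that cover $H$. Then
$$e^{\delta n}\le M(Z)\,M(L)\,M(F_0)\,[F:F_0].$$
One of the four factors is at least $e^{\delta n/4}$.

\medskip\noindent\emph{Case 1: $M(T)\ge e^{\delta n/4}$ for $T=Z$ or $T=F_0$.} There are at most $Dn$ nontrivial weights of $T$. For a set $E$ of such weights put $h(E)=\log M(E,1/6)$, computed in $T$. The function $h$ is subadditive, and $h(E)\lesssim|E|$.

Remove successively non-empty sets $E$ with $h(E)<\delta|E|/(8D)$, as long as possible. The remaining set $E_0$ has $h(E_0)\ge\delta n/8$, so $|E_0|\ge cn$. By Proposition \ref{ent}, $S(E_0)\le1/c$. Pisier's theorem for Abelian groups (\cite{P1,P2}, see also \cite{Bo}) states that a finite set of nontrivial characters has a quasi-independent subset whose proportion depends only on the Sidon constant. This settles Case 1.

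\medskip\noindent\emph{Case 2: $M(L)\ge e^{\delta n/4}$.} By the argument for (d), $L$ is the exponential of a ball of radius $2\pi D$. Hence $\dim L\ge cn$. Each simple factor has dimension at most $D^2$, so a maximal torus $T$ of $L$ has dimension at least $cn$. The weights generate $\hat T$. Thus $\dim T$ of them are linearly independent, and in particular quasi-independent.

\medskip\noindent\emph{Case 3: $[F:F_0]\ge e^{\delta n/4}$.} The group $F/F_0$ embeds in a product of groups of order at most $J$, so its exponent divides $J!$. Hence, for some prime $p\le J$, a Sylow $p$-subgroup $P$ of $F$ has an image of order at least $e^{cn}$ in $F/F_0$.

Let $T$ be a maximal normal Abelian subgroup of $P$. As $P$ is a $p$-group, $T$ is its own centralizer in $P$. Let $T_1=\{t\in T\mid t^p=1\}$ have order $p^k$. Choose $k$ weights of $T$ whose restrictions form a basis of $\hat{T_1}$. They are quasi-independent. Their common kernel meets $T_1$ trivially, so it is trivial, and they generate $\hat T$.

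The group $P$ permutes the weights that occur in any given $\pi$. So the subgroup fixing our $k$ weights has index at most $D^k$ in $P$. That subgroup centralizes $T$, and therefore equals $T$. Finally $T$ has $k$ generators, so its image in $F/F_0$ has order at most $(J!)^k$. Thus $e^{cn}\le(D\,J!)^k$, and $k$ is proportional to $n$.
\end{proof}

\section{Proofs}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{ent} gives (i) $\Leftrightarrow$ (iv), and Proposition \ref{cot} gives (v) $\Rightarrow$ (i). If (i) holds, $C_\Lambda$ is isomorphic to an $\ell_1$-sum of trace classes. Such a space has cotype $2$ \cite{TJ}, so (v) holds.

(i) $\Rightarrow$ (ii). By (e), \eqref{mom} holds with $\varphi(p)\lesssim S(\Lambda)\sqrt p$. Apply Theorem \ref{gap}.

(ii) $\Rightarrow$ (iii). One of the finitely many pieces carries a fixed proportion of $W(A)$. If that piece is standard, we are done. Otherwise we apply Proposition \ref{bdd}, whose hypothesis follows from \eqref{small}.

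(iii) $\Rightarrow$ (iv). For any continuous homomorphism from a compact group $H$ to $G$, we have
$$M(A,1/2)\ge M(B,1/2)\ge1/m_H(\{\delta_B(t,1)\le1/2\}).$$
If $B$ is $C$-standard, take $H=\prod_{\pi\in B}S_\pi$. The ball is contained in a product of balls of radius $1/2$ for classical representations of degrees $n_\pi\ge d_\pi/C$. By Theorem \ref{dim}, their characters have $\psi_2$-norm $\lesssim1$. The proof of \eqref{small}, applied to each factor, gives $\log M(B,1/2)\gtrsim\sum n_\pi^2\ge W(B)/C^2$.

If $B$ is $C$-elementary, take the subgroup $H$ of the definition. By Riesz products, quasi-independent sets are Sidon with a numerical constant. So \eqref{small}, applied to the $\lambda_\pi$, gives $\log M(B,1/2)\gtrsim|B|\ge W(B)/C^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
The two forms of (i) are equivalent by Pisier's theorem recalled at the beginning of \cite{BP}. The implications (i) $\Rightarrow$ (ii) and (iii) $\Rightarrow$ (iv) are clear. Lemma \ref{one} gives (ii) $\Rightarrow$ (iii). Theorem \ref{dim}, together with $\|\chi_k\|_{\psi_2}\le d_k$, gives (iv) $\Rightarrow$ (i).
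\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
Necessity follows from Corollary \ref{local}. Conversely, suppose the condition holds. If infinitely many elements of $\hat G$ have the same degree, $\hat G$ contains an infinite Sidon set by Hutchinson's theorem \cite{Hu1}.

Otherwise we can choose representations $\pi_k$ satisfying the condition, with $d_{\pi_{k+1}}\ge2d_{\pi_k}$. By Corollary \ref{local}, the singletons $\{\pi_k\}$ are uniformly Sidon. If $\pi$ has the largest degree in a finite subset $A$ of this sequence, then $W(A)\le2d_\pi^2$ and $M(A,1/2)\ge M(\{\pi\},1/2)$. By \eqref{small}, the sequence satisfies (iv) of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{deg}]
Only sufficiency needs proof. The sets $\Lambda_d$ satisfy \eqref{mom} with the same $\varphi$. The proof of Theorem \ref{gap} therefore gives constants $C_0,k,D$ such that $N_\pi$ is defined for $d_\pi>D$, and each fiber of $\pi\mapsto N_\pi$ meets each $\Lambda_d$ in fewer than $k$ points.

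On one fiber the degree $d_\pi=rmn$ takes at most $C_0$ values, since $n$ is fixed and $rm\le C_0$. So the fibers are bounded, and $\{\pi\in\Lambda\mid d_\pi>D\}$ is a finite union of standard sets. Thus $\Lambda$ is a finite union of Sidon sets. Condition (iv) of Theorem \ref{main} is clearly stable under finite unions.
\end{proof}

\begin{rem}[An example]
The existence of an infinite Sidon set cannot be read off from $G^0$. Let $G=\prod_{n\ge9}(SU(n)^n\rtimes{\rm Alt}(n))$. The coordinates of $G^0$ form an infinite standard set in $\hat{G^0}$.

On the other hand, $\hat G$ has only finitely many elements of each degree. Moreover, a simple factor $SU(n)$ has $n$ conjugates in $G$, whereas Lemma \ref{one} allows only boundedly many. Hence every Sidon subset of $\hat G$ is finite.
\end{rem}

\end{document}
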